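\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\title{Ahlfors-David regular sets and dimension reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any $n$ points of an Ahlfors-David regular set, or of a doubling set, in a Hilbert space embed
with distortion $1+\e$ into a Euclidean space of dimension $O(\log\log n)$. For these sets this
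improves the Johnson-Lindenstrauss bound exponentially. For every $s>1$ we also construct an
$s$-regular set which requires dimension at least of order $\log\log\log n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of coordinates needed to represent a regular subset of a real
Hilbert space $H$ with small distortion. Closed balls are written $B(x,r)$. A set is
$r$-separated if its distinct points are at distance at least $r$, and an $r$-net of $X$ is a
maximal $r$-separated subset of $X$. A map $f$ has distortion at most $D$ if, after
multiplication by a constant, it satisfies $|x-y|\le|f(x)-f(y)|\le D|x-y|$ for all $x$ and $y$.

\begin{defn}
A closed set $E\subset H$ is \emph{$s$-regular} if it carries a Borel measure $\mu$ with
$r^s\le\mu(B(x,r))\le C_Er^s$ for $x\in E$ and $0<r\le\diam E$. For $d\ge1$, a set $X\subset H$
is \emph{$d$-doubling} if, for $x\in X$ and $0<r\le R$, every $r$-separated subset of
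$X\cap B(x,R)$ has at most $(4R/r)^d$ points.
\end{defn}

If each ball of $X$ can be covered by $2^d$ balls of $X$ of half the radius, then $X$ is
$d$-doubling. By comparison of measures, all subsets of an $s$-regular set $E$ are $d$-doubling
with $d=\max\{1,s+\log C_E\}$.

Mattila and Saaranen \cite{MS} asked when a regular set $F$ contains a bilipschitz copy of a given
$s$-regular set $E$ of smaller dimension. They proved that for bounded $E$ this always happens if
$s<1$. We study the case $F=\R^m$, where for large $m$ there is no topological obstruction. Then
$E$ must at least be bilipschitz equivalent to a subset of $H$. Lang and Plaut \cite{LP}, and
Gupta, Krauthgamer and Lee \cite{GKL}, asked whether every doubling subset of $H$ embeds into
some $\R^m$; see the survey \cite{N}. A counterexample was announced in 2026 by OpenAI \cite{O}.
(That preprint is described here from memory, and no proof below depends on it.) Counterexamples
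in $L_p$, $p>2$, had been found in \cite{LN} and \cite{BGN}.

This leaves the question of how much the doubling property helps. By the Johnson-Lindenstrauss
lemma \cite{JL}, any $n$ points of $H$ embed with distortion $1+\e$ into $\R^m$ with
$m\le C\e^{-2}\log n$. For doubling sets the dimension can be reduced further if the metric is
replaced by a power of it \cite{BRS,GK,NN}, if only nearest neighbours are to be preserved
\cite{IN}, or if the distortion may grow with $n$ \cite{ABN,CGT}. As far as we know, no bound
$m=o(\log n)$ was available with bounded distortion.

Our main result, Theorem \ref{main}, says that a $d$-doubling set of $n$ points in $H$ embeds
with distortion $1+\e$ into $\R^m$ with
$$m\le C\e^{-4}d\log\log n,$$
where $C$ is an absolute constant. Thus a bounded regular set can be represented almost
isometrically, at all distances above $\delta$, with $O(\log\log(1/\delta))$ coordinates.

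The embedding is built from large scales to small ones by adding oscillations which make up for
the missing length, as in the work of Nash \cite{Na} and Tao \cite{T}. The use of a Gaussian
kernel to bound these oscillations comes from \cite{GK}, and the use of the local lemma from
\cite{ABN,CGT,NN}. The difficulty is that the map constructed so far may leave no room in $\R^m$
for further oscillations. In Lemma \ref{flat} we make room: at almost no cost in the Lipschitz
constant, the map can be changed so that its derivative has few large singular values. This rests
on Caffarelli's contraction theorem.

In the last section we show that the dependence on $n$ cannot be removed for any $s>1$. Theorem
\ref{example} gives a compact $s$-regular subset of $\ell^2$ which embeds into no $\R^m$, and
whose nets require dimension at least of order $\log\log\log n$. So the threshold $s=1$ in
\cite{MS} is the right one even for subsets of $H$ and Euclidean targets. The example of \cite{O}
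contains a plane, and its proof is qualitative. We have not been able to close the gap between
$\log\log n$ and $\log\log\log n$.

\section{Some lemmas on doubling sets and Gaussian vectors}

In Sections 2--4, $C$ and $c$ are positive absolute constants which may vary from line to line.
We write $\|A\|$ for the operator norm and $\|A\|_2$ for the Hilbert-Schmidt norm. The letter $g$
stands for a standard Gaussian vector in $\R^N$, and $\gamma$ for its density. No estimate will
depend on $N$. We often use Kirszbraun's theorem: a Lipschitz map from a subset of $H$ to $\R^m$
extends to $H$ with the same Lipschitz constant.

\begin{lemma}\label{partition}
Let $Z$ be an $R$-net of a finite $d$-doubling set $X$. There are functions
$\theta_z:X\to[0,1]$, $z\in Z$, such that $\sum_z\theta_z^2=1$, $\theta_z(x)=0$ when
$|x-z|\ge2R$, and
$$\Big(\sum_z(\theta_z(x)-\theta_z(y))^2\Big)^{1/2}\le24d\,|x-y|/R .$$
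\end{lemma}

\begin{proof}
Put $a=2d$ and $w_z(x)=\exp(-a\min\{|x-z|/R,2\})-e^{-2a}$. The vector $w(x)=(w_z(x))_z$ has
Euclidean norm at least $e^{-a}/2$. Let $\theta=w/|w|$. The estimate is trivial if $|x-y|>R/a$.
Otherwise
$$|w_z(x)-w_z(y)|\le(w_z(x)+e^{-2a})\,2a|x-y|/R,$$
and the left side vanishes unless $z\in B(x,3R)$. There are at most $12^d\le e^{2a}$ such $z$.
Hence $|w(x)-w(y)|\le6a|w(x)||x-y|/R$. Finally,
$|\theta(x)-\theta(y)|\le2|w(x)-w(y)|/|w(x)|$.
\end{proof}

The next lemma says that a $1$-Lipschitz map can remove most of a Gaussian noise added to the
points of a finite set. We need the following form of Caffarelli's theorem \cite{C}, see also
\cite{CP}. If $u$ is a smooth positive probability density on $\R^N$ with finite second moment
and $D^2(-\log u)\le I$, then there is a $1$-Lipschitz map $T$, the gradient of a convex
function, which pushes $u\,dx$ forward to $\gamma\,dx$. By \cite{Mc} it satisfies
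$u=(\gamma\circ T)\det DT$ almost everywhere. The computation below resembles the transport proof
of Talagrand's inequality in \cite{CE}.

\begin{lemma}\label{noise}
For every non-empty finite set $Z\subset\R^N$ there is a $1$-Lipschitz map $P:\R^N\to\R^N$ such
that
$$\E|P(z+g)-z|^2\le2\log\#Z\quad\text{for all }z\in Z.$$
\end{lemma}

\begin{proof}
Let $\zeta$ be a random point of $Z$, independent of $g$, with an arbitrary law $(p_z)$. The
density of $Y=\zeta+g$ is $u(x)=\sum_zp_z\gamma(x-z)$. The function
$u(x)/\gamma(x)=\sum_zp_ze^{\langle x,z\rangle-|z|^2/2}$ has a convex logarithm, so
$D^2(-\log u)\le I$. Let $T$ be as above and $P(x)=x-T(x)$. Almost everywhere $DT$ is symmetric
and $0\le DT\le I$. Therefore $P$ is $1$-Lipschitz.

Both $g$ and $T(Y)$ are standard Gaussian. Integration by parts and the inequality
$1-t\le-\log t$ give
\begin{align*}
\E|P(Y)-\zeta|^2&=\E|g-T(Y)|^2=2N-2\E\langle g,T(\zeta+g)\rangle\\
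&=2\E\tr(I-DT(Y))\le-2\E\log\det DT(Y)\\
&=2\E\log\gamma(g)-2\E\log u(Y).
\end{align*}
Since $u(Y)\ge p_\zeta\gamma(g)$, this is at most $-2\E\log p_\zeta\le2\log\#Z$.

The estimate persists if $P$ is followed by the nearest point projection onto the convex hull of
$Z$. The $1$-Lipschitz maps from $\R^N$ to this hull form a convex set, which is compact for
locally uniform convergence. The quantity $\sum_zp_z\E|P(z+g)-z|^2$ is continuous and convex in
$P$, and linear in $(p_z)$. By the minimax theorem one map $P$ works for all laws $(p_z)$.
\end{proof}

\begin{lemma}\label{gauss}
Let $W$ be a centered Gaussian vector in $\R^m$, $b\ge0$ and $0<\e<1$.

{\rm(i)} If the covariance of $W$ is at most $b^2I/m$, then $|W|\le2b$ with probability at least
$1-e^{-m/2}$.

{\rm(ii)} Suppose that the covariance equals $b^2I/m$, and let $A:\R^N\to\R^m$ be linear with
$\|A\|\le1$ and $\|A\|_2^2\le\e^2m/4$. Then with probability at least $1-3e^{-c\e^2m}$,
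$$(1-\e)b\le|W|\le(1+\e)b\quad\text{and}\quad|A^*W|\le\e b.$$
\end{lemma}

\begin{proof}
A $1$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability
at most $e^{-t^2/2}$. This gives (i) and the last inequality in (ii), because $\E|W|\le b$ and
$\E|A^*W|\le\e b/2$. The rest is the usual tail bound for the $\chi^2$ distribution.
\end{proof}

We shall combine this with the Lov\'asz local lemma \cite{AS}. Suppose that each of finitely many
events has probability at most $p$ and is independent of the family formed by all but at most $M$
of the events, itself counted among these $M$. If $epM\le1$, then with positive probability none
of the events occurs.

\section{Improving Lipschitz maps}

In this section $X\subset\R^N$ is a finite $d$-doubling set and $0<\eta\le1/(20d)$. We put
$\kappa=20d\log(1/\eta)$, so that $\sqrt\kappa\le1/\eta$.

\begin{lemma}\label{flat}
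Let $f:X\to\R^m$ be $1$-Lipschitz. There are a $(1+3\eta)$-Lipschitz map $h:X\to\R^m$ with
$|h-f|\le1/\eta$, and linear maps $A_x:\R^N\to\R^m$, such that for $x,y\in X$,
$$\|A_x\|\le1,\qquad\|A_x\|_2^2\le\kappa,\qquad\|A_x-A_y\|\le2|x-y|,$$
and
$$|h(x)-h(y)-A_x(x-y)|\le4\eta|x-y|\quad\text{if }|x-y|\le\eta.$$
\end{lemma}

\begin{proof}
Extend $f$ to $\R^N$. Let $R=\eta^{-3}$, let $Z$ be an $R$-net of $X$, and take $\theta_z$ from
Lemma \ref{partition}. By the Cauchy-Schwarz inequality,
\begin{equation}\label{weights}
\sum_z|\theta_z(x)^2-\theta_z(y)^2|\le48d|x-y|/R\le3\eta^2|x-y|.
\end{equation}
For $z\in Z$ choose a $1$-net of $X\cap B(z,3R)$. It has at most $(12R)^d\le\eta^{-4d}$ points.
Let $P_z$ be the map given by Lemma \ref{noise} for this net. Comparing $x\in X\cap B(z,3R)$
with a nearest point of the net, we get
\begin{equation}\label{risk}
\big(\E|f(P_z(x+g))-f(x)|^2\big)^{1/2}\le2+\sqrt{8d\log(1/\eta)}\le\sqrt\kappa .
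\end{equation}

The map $h_z(x)=\E f(P_z(x+g))$ is smooth and $1$-Lipschitz on $\R^N$. Since
$Dh_z=D(f\circ P_z)*\gamma$,
\begin{equation}\label{second}
\|Dh_z(x)-Dh_z(y)\|\le\int|\gamma(w-x)-\gamma(w-y)|\,dw\le|x-y|.
\end{equation}
We also have $\partial_ih_z(x)=\E[(f(P_z(x+g))-f(x))g_i]$, and the coordinates $g_i$ are
orthonormal in $L^2$. So (\ref{risk}) and Bessel's inequality give
\begin{equation}\label{local}
|h_z(x)-f(x)|\le\sqrt\kappa,\quad\|Dh_z(x)\|_2^2\le\kappa\qquad\text{for }x\in X\cap B(z,3R).
\end{equation}

Define
$$h(x)=\sum_z\theta_z(x)^2h_z(x),\qquad A_x=\sum_z\theta_z(x)^2Dh_z(x).$$
The bounds for $|h-f|$, $\|A_x\|$ and $\|A_x\|_2$ follow by convexity. The bound for
$\|A_x-A_y\|$ follows from (\ref{weights}) and (\ref{second}). If $|x-y|>R$, then
$|h(x)-h(y)|\le|x-y|+2/\eta\le(1+3\eta)|x-y|$. If $|x-y|\le R$, write
\begin{align*}
h(x)-h(y)={}&\sum_z\theta_z(x)^2(h_z(x)-h_z(y))\\
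&+\sum_z(\theta_z(x)^2-\theta_z(y)^2)(h_z(y)-f(y)).
\end{align*}
Only points $z$ with $|y-z|\le3R$ contribute. By (\ref{weights}) and (\ref{local}) the second sum
has norm at most $3\eta|x-y|$. The first has norm at most $|x-y|$, and by (\ref{second}) it
differs from $A_x(x-y)$ by at most $|x-y|^2$.
\end{proof}

Next we use the room thus obtained to make an arbitrary $1$-Lipschitz map almost isometric on a
range of scales. It is essential that the Lipschitz constant grows only by a multiple of $\eta$,
while $m$ depends on $\eta$ only logarithmically.

\begin{lemma}\label{step}
Let $\eta\le\e\le1/100$, $\tau=\eta^7$, let $q\ge2$ be an integer, and let
$$m\ge C_0\,\e^{-2}qd\log(1/\eta),$$
where $C_0$ is a large absolute constant. For every $1$-Lipschitz map $f:X\to\R^m$ and every
$R>0$ there is a $(1+17\eta)$-Lipschitz map $f':X\to\R^m$ such that $|f'-f|\le2\eta R$ and
$$|f'(x)-f'(y)|\ge(1-40\e)|x-y|\quad\text{if }\tau^qR\le|x-y|\le\tau R.$$
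\end{lemma}

\begin{proof}
By scaling we may assume that $R=\eta^{-2}$. Take $h$ and $A_x$ from Lemma \ref{flat}, and put
$$U_x=(I-A_x^*A_x)^{1/2},\qquad V_x=(I-A_xA_x^*)^{1/2}.$$
These are symmetric contractions of $\R^N$ and $\R^m$. The singular value decomposition shows
that $V_xA_x=A_xU_x$.

Let $Z$ be an $\eta^2$-net of $X$, with the functions $\theta_z$ of Lemma \ref{partition}, and
let $\rho=\eta^4$. Then
\begin{equation}\label{slow}
\rho^2\sum_z(\theta_z(x)-\theta_z(y))^2\le4\eta^2|x-y|^2 .
\end{equation}
If $\theta_z(x)\ne0$, then $\|A_x-A_z\|\le4\eta^2$. Positive semidefinite matrices satisfy
$\|S_1^{1/2}-S_2^{1/2}\|\le\|S_1-S_2\|^{1/2}$, see \cite[Section X.1]{B}. Hence
\begin{equation}\label{frozen}
\|U_x-U_z\|\le3\eta,\quad\|V_x-V_z\|\le3\eta\qquad\text{if }\theta_z(x)\ne0.
\end{equation}

Let $G_z:\R^N\to\R^m$, $z\in Z$, be independent centered Gaussian fields, each having independent
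coordinates with covariance function $(2m)^{-1}\rho^2\exp(-|x-y|^2/\rho^2)$. Only finitely many
of their values will be used. The vector $G_z(x)-G_z(y)$ has covariance $\omega(|x-y|)^2I/m$,
where
$$\omega(t)=\rho\,(1-e^{-t^2/\rho^2})^{1/2}.$$
Note that $\omega(t)\le t$ for all $t\ge0$, and $\omega(t)\ge(1-\eta)t$ for $t\le2\eta^5$. Let
$Y$ be an $\eta\tau^qR$-net of $X$. For $x\in Y$ define
$$\psi(x)=\sum_z\theta_z(x)V_zG_z(U_zx),\qquad f'(x)=h(x)+(1-3\e)\psi(x).$$

We first choose a good realization of the fields. Let $x,y\in Y$, $v=x-y$ and $0<|v|\le\eta^3$.
Then $\psi(x)-\psi(y)=V_xW+W_1+W_2$, where
\begin{align*}
W&=\sum_z\theta_z(x)\big(G_z(U_zx)-G_z(U_zy)\big),\\
W_1&=\sum_z\theta_z(x)(V_z-V_x)\big(G_z(U_zx)-G_z(U_zy)\big),\\
W_2&=\sum_z(\theta_z(x)-\theta_z(y))V_zG_z(U_zy).
\end{align*}
The covariance of $W$ is $b^2I/m$ with $b^2=\sum_z\theta_z(x)^2\omega(|U_zv|)^2$. By
(\ref{frozen}) and (\ref{slow}), the covariances of $W_1$ and $W_2$ are at most
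$9\eta^2|v|^2I/m$ and $4\eta^2|v|^2I/m$. That of $\psi(x)$ is at most $\rho^2I/m$. Call $x\in Y$
good if $|\psi(x)|\le2\rho$ and if, for all $y$ as above,
\begin{equation}\label{good}
|W_1|+|W_2|\le10\eta|v|,\qquad\big||W|-b\big|\le\e b,\qquad|A_x^*W|\le\e b.
\end{equation}

The ball $B(x,6\eta^2)$ contains at most $(24\eta^3\tau^{-q})^d\le M:=\tau^{-qd}$ points of $Y$.
Since $\|A_x\|_2^2\le\kappa\le\e^2m/4$, Lemma \ref{gauss} shows that $x$ fails to be good with
probability at most $CMe^{-c\e^2m}$. This event depends only on the fields $G_z$ with
$|z-x|\le3\eta^2$. It is therefore independent of the family of corresponding events for the
points outside $B(x,6\eta^2)$. As $\log M=7qd\log(1/\eta)$, the local lemma applies when $C_0$ is
large. Fix a realization for which all points of $Y$ are good.

Now we estimate $f'$ on $Y$. If $|x-y|>\eta^3$, then
$$|f'(x)-f'(y)|\le(1+3\eta)|x-y|+4\rho\le(1+7\eta)|x-y|.$$
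Let $v=x-y$ satisfy $0<|v|\le\eta^3$, and put $t=1-3\e$ and $a=|U_xv|$. Thus
$|A_xv|^2+a^2=|v|^2$. By Lemma \ref{flat} and (\ref{good}), $f'(x)-f'(y)$ differs by at most
$14\eta|v|$ from $\xi=A_xv+tV_xW$. Since $V_xA_x=A_xU_x$,
\begin{equation}\label{identity}
|\xi|^2=|A_xv|^2+2t\langle U_xv,A_x^*W\rangle+t^2\big(|W|^2-|A_x^*W|^2\big).
\end{equation}
By (\ref{frozen}), $b\le a+3\eta|v|$. Moreover $2\e+t^2(1+\e)^2\le1$. So (\ref{good}) and
(\ref{identity}) give
$$|\xi|^2\le|A_xv|^2+(a+3\eta|v|)^2\le(1+3\eta)^2|v|^2 .$$
Hence $f'$ is $(1+17\eta)$-Lipschitz on $Y$. If in addition $|v|\le2\tau R=2\eta^5$, then
$a-4\eta|v|\le b\le|v|$, and
$$|\xi|^2\ge|A_xv|^2-2\e|v|^2+(1-8\e)b^2\ge(1-18\e)|v|^2 .$$
In this case $|f'(x)-f'(y)|\ge(1-32\e)|v|$.

Extend $f'$ from $Y$ to $X$ with the same Lipschitz constant. On $Y$ we have
$|f'-f|\le\eta R+2\rho$, and every point of $X$ is within $\eta\tau^qR$ of $Y$. Passing to
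nearest points of $Y$ gives both of the remaining assertions.
\end{proof}

\section{Embeddings into $\R^m$}

Lemma \ref{step} can be applied about $\e/\eta$ times before the Lipschitz constant becomes too
large. For a set of $n$ points it suffices to treat about $\log n$ consecutive ranges of scales
and then start afresh. So we can take $1/\eta$ to be a power of $\log n$.

\begin{thm}\label{main}
Let $X\subset H$ be a $d$-doubling set with at most $n$ points, $n\ge16$, and let $0<\e<1$. Then
$X$ embeds with distortion at most $1+\e$ into a Euclidean space of dimension at most
$C\e^{-4}d\log\log n$.
\end{thm}

\begin{proof}
It is enough to obtain distortion $1+C\e$ for all sufficiently small $\e$. We may assume that
$X\subset\R^n$. We may also assume that $d\le\log n$ and $1/\e\le\log n$, since otherwise the
Johnson-Lindenstrauss lemma gives the result. Let $q=\lceil1/\e\rceil$, let $l$ be the least
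multiple of $q$ with $l\ge\log n$, and put
$$\eta=\e/(100l),\qquad\tau=\eta^7,\qquad m=\lceil C_0\e^{-2}qd\log(1/\eta)\rceil.$$
Then $\eta\le1/(20d)$ and $qm\le C\e^{-4}d\log\log n$. We say that a pair $x,y\in X$ has order
$j\in\Z$ if $\tau^{j+1}<|x-y|\le\tau^j$.

We claim that for every $a\in\Z$ there is a $(1+\e)$-Lipschitz map $f_a:X\to\R^m$ such that
\begin{itemize}
\item[(a)] $|f_a|\le9\eta\tau^a$;
\item[(b)] $f_a(x)=f_a(y)$ for pairs of order at least $a+ql$;
\item[(c)] $|f_a(x)-f_a(y)|\ge(1-C\e)|x-y|$ for pairs of order $j$ with $a\le j<a+(q-1)l$ and
$j\not\equiv a\pmod q$.
\end{itemize}

Start from the zero map and apply Lemma \ref{step} successively with $R=\tau^{a+iq}$ for
$0\le i<(q-1)l/q$. At step $i$ the current map is $\lambda$-Lipschitz with
$\lambda=(1+17\eta)^i$. We divide it by $\lambda$ before applying the lemma, and multiply the
result by $\lambda$. There are at most $l$ steps, and $(1+17\eta)^l\le1+\e$. So the final map $f$
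is $(1+\e)$-Lipschitz. Step $i$ changes the values by at most $4\eta\tau^{a+iq}$, and it
establishes the lower bound $(1-40\e)|x-y|$ for the orders $j$ with $a+iq<j<a+(i+1)q$.

To arrange (b), let $r=\tau^{a+ql}$. For $k=1,\dots,n$ let $S_k=\bigcup_{x\in X}[x_k,x_k+r]$,
where $x_k$ is the $k$th coordinate of $x$, and define $\pi:\R^n\to\R^n$ by
$$\pi(y)_k=y_k-\mathcal L^1(S_k\cap(-\infty,y_k]).$$
Here $\mathcal L^1$ is Lebesgue measure. The map $\pi$ is $1$-Lipschitz, it moves points by at
most $n^{3/2}r$, and $\pi(x)=\pi(y)$ if $x,y\in X$ and $|x-y|\le r$. Extend $f$ to $\R^n$ and put
$f_a=f\circ\pi$. Then (b) holds. Since $\tau^l\le\eta n^{-6}$, we have
$|f_a-f|\le\eta\tau^{a+(q-1)l}$. Summing the changes gives (a). The changes made after step $i$
add up to at most $9\eta\tau^{a+(i+1)q}$, which is less than $9\eta|x-y|$ for the pairs treated
at that step. This proves (c) and the claim.

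Fix $x_0\in X$. For $i=0,\dots,q-1$ let
$$F_i(x)=\sum_{a\equiv i(l+1)\ (\mathrm{mod}\ ql)}(f_a(x)-f_a(x_0)).$$
The series converges by (a) and (b). Consider a pair of order $j$, and let $a$ be the index in
this sum with $a\le j<a+ql$. The smaller indices contribute nothing to $F_i(x)-F_i(y)$, by (b).
The larger ones contribute at most $36\eta\tau^{a+ql}\le36\eta|x-y|$, by (a). Thus $F_i$ is
$(1+C\e)$-Lipschitz. By (c),
$$|F_i(x)-F_i(y)|\ge(1-C\e)|x-y|$$
unless $j\equiv i\pmod q$, or $i(l+1)$ is congruent modulo $ql$ to one of $j+1,\dots,j+l$. The
numbers $i(l+1)$ lie in $[0,ql)$ and are $l+1$ apart. So for each $j$ there are at most three
exceptional $i$. It follows that $q^{-1/2}(F_0,\dots,F_{q-1}):X\to\R^{qm}$ has distortion at most
$1+C\e$.
\end{proof}

\begin{cor}\label{regular}
Let $E\subset H$ be $s$-regular with $\diam E=1$, and let $0<\e<1$ and $0<\delta<1/16$. There is
a $1$-Lipschitz map $f:E\to\R^m$ such that
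$$|f(x)-f(y)|\ge(1-\e)|x-y|\quad\text{whenever }|x-y|\ge\delta,$$
where $m\le K\log\log(1/\delta)$ and $K$ depends only on $s$, $C_E$ and $\e$.
\end{cor}

\begin{proof}
An $(\e\delta/8)$-net of $E$ has at most $(32/(\e\delta))^d$ points, where
$d=\max\{1,s+\log C_E\}$. Embed it with distortion $1+\e/2$, normalize the embedding to have
Lipschitz constant $1$, and extend it to $E$.
\end{proof}

\section{Regular sets which do not embed}

Our example uses the familiar argument of increasing stretch, as in \cite{LP}. From \cite{O} we
borrow the idea of using extremal stretch in two directions to keep many offset vectors nearly
constant, so that a packing argument applies to them. To keep the dimension near one we make the
second direction a search tree, of which only one branch is present at each value of the first
coordinate.

Call a set \emph{$(K,\alpha)$-homogeneous} if its intersection with any ball of radius $R$ can be
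covered by $K(R/\rho)^\alpha$ balls of radius $\rho$, whenever $0<\rho\le R$. Fix an integer
$\nu\ge2$ and let $\alpha=1/\nu$. From now on $K$ denotes constants depending only on $\nu$. For
an integer $k$, sufficiently large in terms of $\nu$, put
$$N=2^k,\qquad\zeta=N^{-\nu},\qquad r=\zeta^2,\qquad T=r^{-2}.$$
In the three lemmas below, $D\ge1$ and $m\ge1$ are any numbers with
\begin{equation}\label{packing}
(25D)^m<N-1 .
\end{equation}
The objects constructed will not depend on them. The set
$$S=\Big\{\tfrac12+\zeta\sum_{i=1}^k\e_i2^{-\nu i}:\e_i\in\{0,1\}\Big\}
\subset[\tfrac12,\tfrac12+\zeta]$$
has $N$ points, is $r$-separated and is $(K,\alpha)$-homogeneous.

We construct a rooted tree of height $2T$. A vertex $v$ of even depth less than $2T$ has one
child $w=(v,\sigma,\sigma')$ for each pair $\sigma<\sigma'$ in $S$. A vertex of odd depth has
three children. Let $H_0$ be a Euclidean space with an orthonormal basis consisting of $e_0$, of
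vectors $e_{v,\sigma}$ for $v$ of even depth and $\sigma\in S$, and of vectors $e_w$ for $w$ of
odd depth.

Each vertex $v$ of even depth gets a pair of points $a_v,b_v\in H_0$, and we write
$l_v=\langle b_v-a_v,e_0\rangle$. The pair of the root is $0,e_0$. Given the pair of $v$, put
\begin{align*}
p_{v,\sigma}&=a_v+\sigma(b_v-a_v)+rl_ve_{v,\sigma},\\
q_w&=a_v+\sigma'(b_v-a_v)+rl_ve_{v,\sigma}+r^2l_ve_w\qquad\text{for }w=(v,\sigma,\sigma').
\end{align*}
The pairs of the three children of $w$ are the three links of the chain
$a_v,p_{v,\sigma},q_w,b_v$. For such a grandchild $v'$ of $v$ we have
$rl_v\le l_{v'}\le\frac23l_v$. Moreover, $(b_{v'}-a_{v'})/l_{v'}$ is obtained from
$(b_v-a_v)/l_v$ by adding an orthogonal vector of length at most $3r$. Hence always
\begin{equation}\label{slope}
l_v\ge r^T\quad\text{and}\quad|b_v-a_v|^2\le10\,l_v^2 .
\end{equation}

Let $P_v=\{p_{v,\sigma}:\sigma\in S\}$ at even depth, with $e_0$ added at the root, and
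$P_w=\{q_w\}$ at odd depth. For any vertex $v$ let $L_v^-$ be the union of $\{0\}$ and the sets
$P_u$ over the proper ancestors $u$ of $v$, and let $L_v=L_v^-\cup P_v$. The new coordinate
introduced with each point shows that
\begin{equation}\label{sep}
L_v^-\cup\theta P_v\ \text{ is $\theta r^{T+2}$-separated for }0<\theta\le1 .
\end{equation}

\begin{lemma}\label{tree}
{\rm(i)} The sets $L_v$ lie in $B(0,K)$ and are $(K,\alpha)$-homogeneous.

{\rm(ii)} There is no family of maps $h_v:L_v\to\R^m$, one for each vertex, such that
$$|x-y|\le|h_v(x)-h_v(y)|\le D|x-y|\quad\text{for }x,y\in L_v,$$
and $|h_w-h_v|\le r^{T+4}$ on $L_v$ whenever $w$ is a child of $v$.
\end{lemma}

\begin{proof}
(i) Consider a branch $v_0,w_0,v_1,w_1,\dots,v_T$. Write $l_j=l_{v_j}$ and
$S_j=P_{v_j}\cup P_{w_j}$, omitting $e_0$ from $S_0$ and putting $S_T=P_{v_T}$. Apart from one
point, $S_j$ is an image of $S$ under a map of bounded distortion, so it is
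$(K,\alpha)$-homogeneous. All the sets $S_i$, $i\ge j$, lie in $B(a_{v_j},Kl_j)$. Since $l_j$
decreases geometrically, the sets $S_j$ with $l_j\le12R$ can together be covered by
$K(R/\rho)^\alpha$ balls of radius $\rho\le R$.

It remains to bound the number of $j$ with $l_j>12R$ for which $S_j$ meets a given ball of radius
$R$. Let $j<i$ be two such indices. The coordinates $e_{v_i,\sigma}$ show that $rl_i\le2R$. In
the coordinate $e_0$, the set $S_j$ lies within $\zeta l_j$ of an endpoint of the interval
between $a_{v_{j+1}}$ and $b_{v_{j+1}}$, while $S_i$ stays at distance at least $l_i/3$ from both
endpoints. Thus $l_i/3-\zeta l_j\le2R<l_i/6$, and so $l_i<6\zeta l_j$. Hence the lengths in
question, except the first, lie in $(12R,2R/r]$, and consecutive ones have ratio less than
$6\zeta$. Since $(6\zeta)^3<r$, there are at most four indices.

(ii) Suppose that the maps exist. For $v$ of even depth put
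$\lambda_v=|h_v(b_v)-h_v(a_v)|/l_v$. By (\ref{slope}), $\lambda_v^2\le10D^2$. As $Tr^2=1$, we get
a contradiction if we show that each such $v$ of depth less than $2T$ has a grandchild $v'$ with
\begin{equation}\label{gain}
\lambda_{v'}^2\ge\lambda_v^2+20D^2r^2 .
\end{equation}

Define the offsets
$$\omega_\sigma=l_v^{-1}\big(h_v(p_{v,\sigma})-(1-\sigma)h_v(a_v)-\sigma h_v(b_v)\big).$$
For a child $w=(v,\sigma,\sigma')$ define $\tilde\lambda$, $\tilde\omega_\sigma$ and
$\tilde\omega_{\sigma'}$ like $\lambda_v$, $\omega_\sigma$ and $\omega_{\sigma'}$, but using
$h_w$ instead of $h_v$. This changes each quantity by at most $2r^4$. Let also
$$\tilde\omega=l_v^{-1}\big(h_w(q_w)-(1-\sigma')h_w(a_v)-\sigma'h_w(b_v)\big).$$
Give the three children $v'$ of $w$ the weights $l_{v'}/l_v$. The weighted mean of the numbers
$|h_w(b_{v'})-h_w(a_{v'})|^2/l_{v'}^2$ equals $\tilde\lambda^2+\Delta$, where
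$$\Delta=\frac{|\tilde\omega_\sigma|^2}{\sigma}
+\frac{|\tilde\omega-\tilde\omega_\sigma|^2}{\sigma'-\sigma}
+\frac{|\tilde\omega|^2}{1-\sigma'} .$$
These numbers differ from $\lambda_{v'}^2$, and $\tilde\lambda^2$ differs from $\lambda_v^2$, by
at most $16Dr^4$. So (\ref{gain}) follows if $w$ can be chosen with $\Delta\ge25D^2r^2$.

If $|\omega_\sigma|\ge6Dr$ for some $\sigma<\max S$, any $\sigma'>\sigma$ will do. Otherwise
$N-1$ offsets lie in $B(0,6Dr)$. By (\ref{packing}) and comparison of volumes, there are
$\sigma<\sigma'$ with $|\omega_\sigma-\omega_{\sigma'}|\le r/2$. For this choice
$$|\tilde\omega-\tilde\omega_{\sigma'}|=|h_w(q_w)-h_w(p_{v,\sigma'})|/l_v\ge r,$$
and therefore $|\tilde\omega-\tilde\omega_\sigma|\ge r/3$. Since $\zeta\le(25D)^{-2}$, we get
$\Delta\ge r^2/(9\zeta)\ge25D^2r^2$.
\end{proof}

Next we spread the tree along an interval. Given an integer $M$, define the energy of a vector
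valued function $F$ on $[0,1]$ by
$$\en(F)=M\sum_{i=1}^M|F(i/M)-F((i-1)/M)|^2 .$$

\begin{lemma}\label{gadget}
There are a power of two $M\ge N^2$ with $\log\log M\le Kk$, and a finite family $\Gamma$ of
$1$-Lipschitz functions $\gamma:[0,1]\to H_0$, with the following properties. The family contains
$0$. Its members vanish outside $[1/4,3/4]$ and are affine on each interval $[(i-1)/M,i/M]$.
Moreover:

{\rm(i)} The set $\Gamma(t)=\{\gamma(t):\gamma\in\Gamma\}$ is $(K,\alpha)$-homogeneous, has at
most $M^\alpha$ points, and is $M^{-1}\dist(t,M^{-1}\Z)$-separated.

{\rm(ii)} Let $F_\gamma:[0,1]\to\R^m$, $\gamma\in\Gamma$, satisfy
$|F_\gamma(t)-F_{\gamma'}(t)|\le D|\gamma(t)-\gamma'(t)|$, and also
$|F_\gamma(t)-F_{\gamma'}(t)|\ge|\gamma(t)-\gamma'(t)|$ whenever the right side is at least
$1/M$. Then for some $\gamma\in\Gamma$,
$$\en(F_\gamma)\ge|F_0(1)-F_0(0)|^2+2D^2\en(\gamma)+1/M .$$
\end{lemma}

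\begin{proof}
Put $\kappa=r^{4T}$, $\beta=\kappa^{2T+1}$ and $M=\beta^{-2}$. We attach to each vertex $v$ an
interval $I_v$ with midpoint $t_v$, beginning with $[1/4,3/4]$ at the root. Divide
$[t_v,t_v+N^2\kappa|I_v|]$ into $N^2$ equal intervals, and give different ones to the children of
$v$. Let $\chi_v$ be the continuous function which is $0$ outside $I_v$, is $1$ on the middle
half of $I_v$, and is affine on the two outer quarters. Let $\Gamma$ consist of $0$ and of the
functions $\beta\chi_vp$ with $p\in P_v$. Their slopes are at most $K\kappa\le1$. Their break
points, and the points $t_v$, belong to $M^{-1}\Z$.

If $\Gamma(t)\ne\{0\}$, let $v$ be the deepest vertex with $\theta=\chi_v(t)>0$. Then
$\Gamma(t)=\beta(L_v^-\cup\theta P_v)$ and $\theta\ge\dist(t,M^{-1}\Z)$. This set has at most
$2+(T+1)(N+1)$ points. So (i) follows from Lemma \ref{tree}(i) and (\ref{sep}).

In (ii), all the $F_\gamma$ agree at $0$ and at $1$. Subtracting the affine function with these
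end values lowers each energy by $|F_0(1)-F_0(0)|^2$. We may therefore assume that the end values
are zero. Suppose that the conclusion fails.

Each $p\in L_v$ determines a function $\gamma_p\in\Gamma$, namely $0$ if $p=0$, and
$\beta\chi_up$ if $p\in P_u$, where $u$ is $v$ or an ancestor of $v$. It satisfies
$\gamma_p(t_v)=\beta p$ and $\en(\gamma_p)\le K\beta^2/|I_v|$. Hence
$\en(F_{\gamma_p})\le KD^2\beta^2/|I_v|$. Define
$$h_v(p)=\beta^{-1}F_{\gamma_p}(t_v).$$
Since $\beta L_v$ is $1/M$-separated, $h_v$ satisfies the bilipschitz inequalities of Lemma
\ref{tree}(ii). For a child $w$ of $v$, the Cauchy-Schwarz inequality gives
$$|h_w(p)-h_v(p)|^2\le\beta^{-2}|t_w-t_v|\,\en(F_{\gamma_p})\le KD^2N^2\kappa\le r^{2T+8},$$
where we used $D\le N$. This contradicts Lemma \ref{tree}(ii).
\end{proof}

\begin{lemma}\label{iterate}
There are a compact $(K,1+4\alpha)$-homogeneous set $X_k\subset B(0,3)\subset\ell^2$ and a number
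$0<\delta_k<1/16$ with $\log\log\log(1/\delta_k)\le Kk$, such that no $D$-Lipschitz map
$f:X_k\to\R^m$ satisfies $|f(x)-f(y)|\ge|x-y|$ for all pairs with $|x-y|\ge\delta_k$.
\end{lemma}

\begin{proof}
Let $J=M^2$ and $\delta_k=M^{-J}$. We work in $\R\oplus H_0\oplus\dots\oplus H_{J-1}$, where the
$H_j$ are orthogonal copies of $H_0$. Extend each $\gamma\in\Gamma$ with period $1$, and let
$\gamma^j(t)=M^{-j}\gamma(M^jt)$, regarded as a function with values in $H_j$.

The only segment of generation $0$ is $[0,1]\times\{0\}$. Suppose that a segment of generation
$j<J$ is the graph of an affine function $z$ over an interval $I$ of length $M^{-j}$. We call the
graphs of $z+\gamma^j$ over $I$, $\gamma\in\Gamma$, arcs of generation $j$. Each arc consists of
$M$ affine pieces over intervals of length $M^{-j-1}$. Those pieces whose slope has norm at most
$1$ are the segments of generation $j+1$. Let $X_k$ be the union of all arcs.

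Suppose that $f$ exists. For an affine piece with endpoints $x,y$ and slope $z'$, lying over an
interval of length $\ell$, let
$$Q=\ell^{-2}|f(x)-f(y)|^2-2D^2|z'|^2\le D^2(1-|z'|^2).$$
The initial segment has $Q\ge0$. Given a segment of generation $j<J$ over $[t_0,t_0+\ell]$ with
$Q\ge0$, apply Lemma \ref{gadget}(ii) to
$$F_\gamma(t)=\ell^{-1}f\big(t_0+\ell t,\,(z+\gamma^j)(t_0+\ell t)\big).$$
The mean of $Q$ over the pieces of the arc given by $\gamma$ is
$\en(F_\gamma)-2D^2(|z'|^2+\en(\gamma))$. So on some piece of some arc, $Q$ exceeds its value on
the given segment by at least $1/M$. That piece has $Q\ge0$, hence slope at most $1$, and it is a
segment of generation $j+1$. After $J$ steps we reach $Q\ge M>D^2$, which is impossible.

To prove homogeneity, consider first, for fixed $t$, the product
$$\Pi(t)=\prod_{j<J}M^{-j}\Gamma(M^jt).$$
Its $j$th factor lies in $B(0,M^{-j})$. Let $j_1<j_2<\dots$ be the indices of the factors
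different from $\{0\}$. For these indices $\dist(t,M^{-j}\Z)\ge M^{-j}/4$. By Lemma
\ref{gadget}(i), distinct points of the factor $j_i$ are at distance at least
$$M^{-1}\dist(t,M^{-j_i-1}\Z)\ge M^{-j_{i+1}-1}/4\ge M^{-j_{i+2}}/4,$$
provided that $j_{i+2}$ exists.

Intersect $\Pi(t)$ with a ball of radius $R$, and let $\rho\le R$. Among the coordinates $j_i$
with $M^{-j_i}>8R$, all but the last two are constant on the intersection. The range of each of
these two can be covered by $K(R/\rho)^\alpha$ balls of radius $\rho$. The same holds for the
last coordinate with $\rho\le M^{-j}\le8R$, and the other coordinates in this range together take
at most $(8R/\rho)^\alpha$ values. The coordinates with $M^{-j}<\rho$ contribute a vector of
length at most $2\rho$. Hence $\Pi(t)$ is $(K,4\alpha)$-homogeneous.

Now let $\rho\le1$ be a power of two, and let $M^{-j-1}<\rho\le M^{-j}$. Every point of $X_k$ is
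within $2\rho$ of an arc of generation at most $j$. Such an arc is a $2$-Lipschitz graph over an
interval with endpoints in $\rho\Z$. So $X_k$ lies within $5\rho$ of
$\bigcup_{t\in\rho\Z}\{t\}\times\Pi(t)$. It follows that $X_k$ is
$(K,1+4\alpha)$-homogeneous.
\end{proof}

\begin{thm}\label{example}
For every $s>1$ there are a compact $s$-regular set $E\subset\ell^2$ and constants $c,\delta_0>0$
with the following property. If $D\ge2$, $0<\delta<\delta_0$, and $f:E\to\R^m$ is a $D$-Lipschitz
map with $|f(x)-f(y)|\ge|x-y|$ whenever $|x-y|\ge\delta$, then
$$m\ge c\,\frac{\log\log\log(1/\delta)}{\log D}.$$
In particular, $E$ has no bilipschitz embedding into any $\R^m$.
\end{thm}

\begin{proof}
Choose $\nu$ so that $s'=1+4\alpha<s$. Fix a unit vector $u\in\ell^2$, and let $X$ be the union
of $\{0\}$ and the sets $10^{-k}(X_k+5u)$ for all large $k$. These sets lie in the separated
annuli $2\le10^k|x|\le8$. Summing a geometric series, we see that the compact set $X$ is
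$(K,s')$-homogeneous.

We enlarge $X$ to a regular set by the method of \cite[Section 5]{MS}. Take an $s$-regular Cantor
set $A$ in some $\R^p$, with $1\le|x|\le3/2$ on $A$. For $i\ge0$ let $Z_i$ be a $2^{-i}$-net of
$X$, and put
$$E=(X\times\{0\})\cup\bigcup_{i\ge0}(Z_i\times2^{-i}A)\subset\ell^2\oplus\R^p\cong\ell^2 .$$
This set is compact. Give each copy $\{z\}\times2^{-i}A$ its regular measure, normalized to have
mass $2^{-is}$, and let $\mu$ be the sum of these measures.

Each copy is at distance at least $2^{-i}/4$ from the rest of $E$. So a ball of radius $R$ either
meets $E$ only in a single copy, or meets only copies with $2^{-i}\le8R$. In the latter case it
meets at most $K(2^iR)^{s'}$ of them for each $i$. Since $s'<s$, its measure is in both cases at
most a constant times $R^s$. Conversely, let $x\in E$ and $R\le\diam E$. Either $x$ belongs to a
copy with $2^{-i}\ge R/10$, or $B(x,R)$ contains a copy with $R/20\le2^{-i}\le R/10$. In both
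cases $\mu(B(x,R))$ is at least a constant times $R^s$. Thus a multiple of $\mu$ shows that $E$
is $s$-regular.

Given a small $\delta$, take the largest $k$ with $\delta\le10^{-k}\delta_k$. Then
$\log\log\log(1/\delta)\le Kk$. Restricting $f$ to the copy of $X_k$ and rescaling, we conclude
from Lemma \ref{iterate} that (\ref{packing}) fails. Thus $(25D)^m\ge2^k-1$, which gives the
theorem.
\end{proof}

Finally, a $\delta$-net of this set $E$ has $n$ points with $n$ comparable to $\delta^{-s}$.
Suppose that it embeds into $\R^m$ with distortion $D$. Extend the normalized embedding to $E$
and multiply it by $2$. The resulting map satisfies the hypothesis of Theorem \ref{example} with
$2D$ and $8D\delta$ in place of $D$ and $\delta$. Hence, for any fixed distortion, the factor
$\log\log n$ in Theorem \ref{main} cannot be replaced by $o(\log\log\log n)$.

\end{document}
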